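\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rmk}[lem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{On the colored Tverberg problem in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The colored Tverberg theorem of type B, due to Vre\'cica and \v{Z}ivaljevi\'c, implies that $d$ large color classes in $\RR^d$ span $d$ vertex-disjoint rainbow simplices with a common point, provided that $d$ is a prime power. For $d=2$ this is the non-planarity of $K_{3,3}$. For the remaining values of $d$, the obstruction on which the proof rests vanishes. We show that the statement is nevertheless true in every dimension, with classes of size $2^{O(d^2)}$. It also holds for piecewise linear maps, as long as the number of linear pieces is subexponential in the size of the classes, and in this form it fails in high codimension.
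\end{abstract}

\section{Introduction}

Given $k+1$ color classes of points in $\RR^d$, a \emph{rainbow simplex} is the convex hull of $k+1$ points, one of each color. Let $T(r,k,d)$ be the least $t$ such that any $k+1$ classes of size $t$ span $r$ vertex-disjoint rainbow simplices with a common point. Generic points show that $T(r,k,d)$ can be finite only if $r(d-k)\le d$. Under this condition, $T(r,k,d)\le 2r-1$ whenever $r$ is a prime power, and the same holds for continuous maps \cite{zv}, \cite{vz}, \cite{guide}. The case $k<d$ is known as the colored Tverberg theorem of type B.

If $k=d$, finiteness for all $r$ follows by passing to a larger prime. If $k<d$, a larger prime may violate the condition $r(d-k)\le d$, and it is not known in general whether $T(r,k,d)$ is finite. In the extreme case $r(d-k)=d$, with $r$ not a prime power, the equivariant obstruction vanishes by a theorem of \"Ozaydin \cite{ozaydin}, and for $d-k\ge2$ the continuous statement is false \cite{mw}, \cite{amsw}. The closest positive result is P\'or's universality theorem \cite{por}, conjectured in \cite{bln}. It finds the $r$ simplices in any large \emph{uncolored} point set (see also \cite{frick}, \cite{bfs}), but it passes to a subsequence which may consist of a single color.

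We settle the finiteness question in codimension one, where to our knowledge it was open already for six colors in $\RR^6$:

\begin{thm}\label{affine}
For every $d\ge2$ there is $t=2^{O(d^2)}$ such that any $d$ color classes of $t$ points in $\RR^d$ span $d$ vertex-disjoint rainbow simplices with a common point. Hence $T(r,d-1,d)$ is finite if and only if $r\le d$.
\end{thm}

The simplices need not be flat. Let $V_1,\ldots,V_d$ be disjoint sets of size $t$, and let $K=V_1*\cdots*V_d$ be the complex whose faces are the sets with at most one vertex in each $V_i$. A continuous map on $K$ \emph{has $M$ pieces} if it is affine on the simplices of some subdivision of $K$ with $M$ facets. Put
\[
\eta=\frac{1}{2^{d(d-1)}(d+2)!},\qquad A=\frac{40d^3}{\eta^2}.
\]

\begin{thm}\label{pl}
Let $d\ge 2$, and let $f:K\to\RR^d$ have $M$ pieces, where $t\ge A\ln(M+1)$. Then $K$ has $d$ pairwise disjoint facets whose images have a common point.
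\end{thm}

Theorem \ref{affine} is the case $M=t^d$. Indeed $\ln(t^d+1)\le d\sqrt t$, so $t=(dA)^2$ is enough.

\begin{rmk}
By a theorem of Erd\H{o}s \cite{erdos}, a $d$-uniform hypergraph on $n$ vertices with no copy of $K$ has $O(n^{d-1/t^{d-1}})$ edges. So for every $d$ there is $\varepsilon>0$ with the following property: a family of $(d-1)$-simplices on $n$ points of $\RR^d$, in which no $d$ vertex-disjoint members have a common point, has $O(n^{d-\varepsilon})$ members.
\end{rmk}

\begin{rmk}
We do not obtain the class size $2d-1$ that is known for prime powers, and we do not treat arbitrary continuous maps. The finiteness of $T(r,k,d)$ for $k\le d-2$ and general $r$ is left open.
\end{rmk}

Section 2 constructs cochains that record how $f(K)$ meets a triangulation of space. Section 3 shows that in a counterexample these cochains would almost factor through a complex of dimension $d-1$, and that this is impossible. At the end we show that Theorem \ref{pl} has no analogue in high codimension.

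\section{Construction}

All chains and cochains have coefficients in $\ZZ_2$. For $-1\le k\le d-1$, let $C^k$ be the space of functions on the $k$-dimensional faces of $K$, and let $\delta$ be the coboundary operator. For $\alpha\in C^k$ define
\[
\|\alpha\|=\frac{\#\{\tau:\alpha(\tau)=1\}}{t^{k+1}}.
\]
Let $H=C^{d-1}/\delta C^{d-2}$, and write $[\alpha]\in H$ for the class of $\alpha\in C^{d-1}$. The norm of a class is the least norm of a representative. All these norms satisfy the triangle inequality.

For $a,b\in V_1\times\cdots\times V_d$, the \emph{octahedron} $O=O(a,b)$ is the sum of the $2^d$ facets obtained by choosing $a_i$ or $b_i$ for each $i$. It is a $(d-1)$-cycle, and it is zero if $a_i=b_i$ for some $i$. A fraction of the octahedra always means a fraction of the $t^{2d}$ pairs $(a,b)$.

Let $f$ be affine on the simplices of a subdivision $K'$ of $K$, and assume that the images of the vertices of $K'$ are in general position. For $q\notin f(O)$, let $w_O(q)$ be the winding number of $f|_O$ around $q$ modulo $2$, that is, the parity of the number of times a generic path from $q$ to infinity crosses $f(O)$. It is constant on each component of $\RR^d\setminus f(O)$.

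Take a triangulated polyhedral ball $B\subset\RR^d$ with $f(K)$ in its interior, such that the vertices of $B$ together with the images of the vertices of $K'$ are in general position. Adding an abstract cone over $\partial B$ with apex $\infty$ gives a triangulated $d$-sphere $S$. For a $k$-simplex $\sigma$ of $B$ with $1\le k\le d$, define $F(\sigma)\in C^{d-k}$ by
\[
F(\sigma)(\tau)=\#\{x\in\tau: f(x)\in\sigma\}\bmod 2 .
\]
Put $F(\sigma)=0$ if $\infty\in\sigma$, and extend $F$ linearly to chains. By general position, a $k$-simplex of $B$ meets the image of a $(d-k+1)$-simplex of $K'$ in a segment or not at all. Counting the endpoints of these segments gives
\begin{equation}\label{chain}
\delta F(\sigma)=F(\partial\sigma)\qquad(2\le\dim\sigma\le d).
\end{equation}
For a vertex $v$ of $S$ define $F(v)=[F(\gamma)]\in H$, where $\gamma$ is an edge path from $\infty$ to $v$. Every $1$-cycle of $S$ is a boundary, so by (\ref{chain}) this does not depend on $\gamma$. Thus
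\begin{equation}\label{edge}
[F(uv)]=F(u)+F(v)\qquad\text{for every edge } uv.
\end{equation}
The value of the class $F(v)$ on an octahedron $O$ is $w_O(v)$, where we set $w_O(\infty)=0$. Finally, the image of each vertex of $K$ lies in exactly one $d$-simplex of $B$. So if $z$ is the sum of all the $d$-simplices of $S$, then
\begin{equation}\label{one}
F(z)=\mathbf{1},
\end{equation}
where $\mathbf 1\in C^0$ is the constant function. Note that $\|\mathbf 1\|=d$.

\begin{rmk}
The map $F$, and the technique of filling small cochains one dimension at a time, come from Gromov's proof of the topological overlap theorem \cite{gromov} (see also \cite{karasev}, \cite{dkw}). Lemma \ref{fill} below is the known coboundary expansion of $K$ \cite{gromov}, \cite{dk}; we include its proof. In Gromov's argument the values $F(v)$ are assumed to be small. Here they may be large. We show instead that they are nearly constant on the members of a cover of multiplicity $d$, and then argue as in Lebesgue's covering theorem.
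\end{rmk}

\section{Proof of Theorem \ref{pl}}

Suppose that $f$ is a counterexample. Since $t\ge d$, any $d$ disjoint faces extend to $d$ disjoint facets, so no $d$ pairwise disjoint faces of $K$ have images with a common point. By compactness this survives a small perturbation, and we may assume that $f$ is in general position, as in Section 2.

\begin{lem}\label{fill}
\textup{(a)} Let $\alpha\in C^k$. Assume that either $0\le k\le d-2$ and $\delta\alpha=0$, or $k=d-1$ and $[\alpha]=0$. Then $\alpha=\delta\beta$ for some $\beta$ with $\|\beta\|\le 2^d\|\alpha\|$.

\textup{(b)} The norm of a class in $H$ is at most the fraction of the octahedra on which its value is $1$.
\end{lem}
\begin{proof}
Choose $a_i\in V_i$ uniformly and independently. Define operators on cochains by
\[
(\delta_i\alpha)(\tau)=\begin{cases}\alpha(\tau\setminus V_i)&\text{if }\tau\cap V_i\neq\emptyset\\0&\text{otherwise,}\end{cases}
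\qquad
(h_i\alpha)(\tau)=\begin{cases}\alpha(\tau\cup\{a_i\})&\text{if }\tau\cap V_i=\emptyset\\0&\text{otherwise,}\end{cases}
\]
and $\pi_i=\id+\delta_ih_i+h_i\delta_i$. Explicitly, $(\pi_i\alpha)(\tau)=0$ if $\tau$ misses $V_i$, and otherwise
\[
(\pi_i\alpha)(\tau)=\alpha(\tau)+\alpha\big((\tau\setminus V_i)\cup\{a_i\}\big).
\]
We have $\delta=\sum_i\delta_i$ and $\delta_i^2=0$, and operators with different indices commute. It follows that $\pi_i$ commutes with $\delta$, and that $\delta h_i+h_i\delta=\id+\pi_i$. Put $h=\sum_{i=1}^d\pi_1\cdots\pi_{i-1}h_i$ and $\pi=\pi_1\cdots\pi_d$. A telescoping sum gives
\begin{equation}\label{homotopy}
\delta h+h\delta=\id+\pi .
\end{equation}
Averaging over $a_i$ gives $\mathbb{E}\|h_i\alpha\|\le\|\alpha\|$ and $\mathbb{E}\|\pi_i\alpha\|\le2\|\alpha\|$. By independence, $\mathbb{E}\|h\alpha\|\le2^d\|\alpha\|$.

The operator $\pi$ vanishes on $C^k$ for $k\le d-2$. As it commutes with $\delta$, it also vanishes on $\delta C^{d-2}$. So under the assumptions of (a), equation (\ref{homotopy}) reads $\alpha=\delta h\alpha$, and a suitable choice of $a$ proves (a).

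For any $\alpha\in C^{d-1}$, equation (\ref{homotopy}) gives $[\alpha]=[\pi\alpha]$. The value of $\pi\alpha$ on the facet $b$ is $\alpha(O(a,b))$. Hence $\mathbb{E}\|\pi\alpha\|$ is the fraction of the octahedra on which $\alpha$ is $1$, and (b) follows.
\end{proof}

Call two components of $\RR^d\setminus f(K)$ \emph{far} if $w_O$ takes different values on them for more than an $\eta$ fraction of the octahedra $O$. Such an octahedron is said to \emph{distinguish} them. The next lemma is a greedy $\varepsilon$-net construction, and it is the only place where the number of pieces matters.

\begin{lem}\label{net}
There are subcomplexes $K_1,\ldots,K_d$ of $K$, with pairwise disjoint vertex sets, such that for every $j$, no component of $U_j=\RR^d\setminus f(K_j)$ contains a far pair.
\end{lem}
\begin{proof}
The set $f(K)$ is contained in $M$ hyperplanes, so its complement has at most $(M+1)^d$ components, and there are at most $(M+1)^{2d}$ far pairs. Let $m=\lfloor\eta t/(8d^2)\rfloor$. The assumption on $t$ gives
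\[
m>\frac{5d}{\eta}\ln(M+1)-1\ge\frac{4d}{\eta}\ln(M+1).
\]
We build $K_1,\ldots,K_d$ in turn. Each is a union of at most $m$ octahedra which together distinguish all the far pairs, and all the chosen octahedra are vertex-disjoint.

At any moment at most $2dm$ vertices of each $V_i$ have been used. The fraction of the octahedra that involve a used vertex is therefore at most $2d\cdot2dm/t\le\eta/2$. So each far pair is distinguished by at least an $\eta/2$ fraction of the octahedra, even if we count only those that avoid the used vertices. By averaging, one of these distinguishes at least an $\eta/2$ fraction of the far pairs not yet distinguished by an octahedron of $K_j$, and we add it to $K_j$. Since $(M+1)^{2d}e^{-\eta m/2}<1$, no pair is left after at most $m$ steps.

If $O$ is one of the octahedra chosen for $K_j$, then $w_O$ is constant on each component of $U_j$. Thus such a component contains no far pair.
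\end{proof}

\begin{cor}\label{labels}
We can choose the triangulation $S$, a labeling $\varphi$ of its vertices, and a class $F(\ell)\in H$ for every label $\ell$, so that:
\begin{enumerate}
\item[\textup{(i)}] $\|F(\sigma)\|\le\eta$ for every simplex $\sigma$ of positive dimension;
\item[\textup{(ii)}] every $d$-simplex has two vertices with the same label;
\item[\textup{(iii)}] $\|F(v)+F(\varphi(v))\|\le\eta$ for every vertex $v$.
\end{enumerate}
\end{cor}
\begin{proof}
For $q\in\RR^d$, take a maximal family of pairwise disjoint faces whose images contain $q$, and let $Z(q)$ be the set of their vertices. There are fewer than $d$ faces in the family, so $|Z(q)|\le d^2$. By maximality and compactness, $q$ has an open neighborhood $N(q)$ that misses the images of all the faces disjoint from $Z(q)$.

The complexes $K_j$ are vertex-disjoint, so $\bigcap_j f(K_j)=\emptyset$, and the open sets $U_1,\ldots,U_d$ cover $\RR^d$. Triangulate $B$ so finely that the closed star in $B$ of every vertex $v$ lies in some $N(q)$ and in some $U_{j(v)}$, and that the closed stars of the vertices of $\partial B$ miss $f(K)$. These conditions persist when we move the vertices slightly into general position.

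If $\sigma\subset N(q)$, then every face in the support of $F(\sigma)$ meets $Z(q)$. A vertex of $K$ lies in at most $2^dt^l$ faces of dimension $l$, so $\|F(\sigma)\|\le d^22^d/t\le\eta$. This proves (i).

Let $\varphi(v)$ be the pair consisting of $j(v)$ and the component of $U_{j(v)}$ that contains $v$. For $v\in\partial B$ we take $j(v)=1$. All these vertices lie in the unbounded component of $U_1$, and we give $\infty$ the same label as them. If $u,v$ are adjacent and $j(u)=j(v)$, then $\varphi(u)=\varphi(v)$, because an edge of $B$ lies in the stars of its endpoints. A $d$-simplex has $d+1$ vertices and $j$ takes only $d$ values, which proves (ii).

For each label $\ell$ choose a vertex $u$ with this label, and put $F(\ell)=F(u)$. If $\varphi(v)=\ell$, then by Lemma \ref{net} we have $w_O(u)\ne w_O(v)$ for at most an $\eta$ fraction of the octahedra. Now (iii) follows from Lemma \ref{fill}(b).
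\end{proof}

Regard the labels as new vertices. Let $Y$ be the abstract simplicial complex whose faces are the subsets of the sets $\sigma\cup\varphi(\sigma)$, for $\sigma\in S$. It contains $S$ as a subcomplex.

\begin{cor}\label{extend}
The map $F$ extends to the simplices of $Y$ of dimension at most $d$, in such a way that $F(\partial s)=0$ for every $(d+1)$-simplex $s$ of $Y$.
\end{cor}
\begin{proof}
Put $\varepsilon_1=3\eta$ and $\varepsilon_k=2^d(k+1)\varepsilon_{k-1}$. By induction on $k=1,\ldots,d$, we define $F(s)\in C^{d-k}$ for the $k$-simplices $s$ of $Y$, so that (\ref{chain}) and (\ref{edge}) hold and $\|F(s)\|\le\varepsilon_k$. On $S$ we keep the given values, which is possible by (i).

Each endpoint of a new edge $xy$ is a vertex of $S$ or the label of one, and these two vertices of $S$ can be taken equal or adjacent. By (i), (iii) and (\ref{edge}), $\|F(x)+F(y)\|\le3\eta$. Let $F(xy)$ be a representative of $F(x)+F(y)$ of least norm.

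Let $s$ be a new $k$-simplex with $2\le k\le d$, and put $\alpha=F(\partial s)$, so that $\|\alpha\|\le(k+1)\varepsilon_{k-1}$. If $k=2$, then $[\alpha]=0$ by (\ref{edge}). If $k\ge3$, then $\delta\alpha=F(\partial\partial s)=0$ by (\ref{chain}). In both cases Lemma \ref{fill}(a) provides $F(s)$ with $\delta F(s)=\alpha$ and $\|F(s)\|\le\varepsilon_k$.

Finally, let $s$ be a $(d+1)$-simplex. Then $F(\partial s)\in C^0$ is a cocycle by (\ref{chain}). As $K$ is connected, it equals $0$ or $\mathbf 1$. But
\[
\|F(\partial s)\|\le(d+2)\varepsilon_d=\frac32\,\eta\,2^{d(d-1)}(d+2)!=\frac32<\|\mathbf 1\|,
\]
so it equals $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pl}]
The inclusion of $S$ in $Y$ and the simplicial map $\varphi:S\to Y$ are contiguous, since $\sigma\cup\varphi(\sigma)$ is always a face of $Y$. So they induce the same map in homology. By (ii), $\varphi$ collapses every $d$-simplex, and sends the cycle $z$ to zero. Hence $z=\partial y$ for some $(d+1)$-chain $y$ of $Y$. Corollary \ref{extend} now gives $F(z)=0$, which contradicts (\ref{one}).
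\end{proof}

\subsection*{Higher codimension}

The proof used only a bound on the number of pieces of $f$, and not the convexity of the simplices. In high codimension such a bound is not enough. We deduce this from the counterexamples to the topological Tverberg conjecture, in the following form \cite{amsw}: if $r$ is not a prime power and $n\ge2r+1$, then there is a continuous map from the simplex with $(r-1)(n+1)+1$ vertices to $\RR^n$, under which no $r$ pairwise disjoint faces have images with a common point.

\begin{prop}
Suppose that $r$ is not a prime power and $j\ge2r+2$. Let $d=rj$ and $k=(r-1)j$, so that $r(d-k)=d$. Then for every $t$, the join of $k+1$ sets of size $t$ has a map to $\RR^d$ with $O(t^{k+1})$ pieces, under which no $r$ pairwise disjoint faces have images with a common point.
\end{prop}
\begin{proof}
Let $\Delta\subset\RR^{k+1}$ be the standard simplex, and let $g:\Delta\to\RR^{j-1}$ be a map as above. By approximation we may take $g$ to be piecewise linear. There is $0<\theta<1$ with the following property: if $z^1,\ldots,z^r\in\Delta$, and in each coordinate at most one of them exceeds $\theta$, then the points $g(z^a)$ are not all equal. Otherwise, letting $\theta\to0$ would produce $r$ points with disjoint supports and equal images.

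Number the vertices of each class by $1,\ldots,t$. A point of the join is given by weights $\lambda\in\Delta$ and a vertex $x_i$ of each class. Put $y=(\lambda_i\theta^{x_i})_{i=1}^{k+1}$ and $|y|=\sum_iy_i$, and map the point to
\[
\big(\lambda,\ |y|,\ |y|\,g(y/|y|)\big)\in\Delta\times\RR\times\RR^{j-1}.
\]
The target lies in an affine space of dimension $k+j=d$, and on each facet this map has as many pieces as $g$.

Suppose that $r$ points of pairwise disjoint faces have the same image, and let $y^1,\ldots,y^r$ be their vectors. They share $\lambda$ and $|y|$, and the points $z^a=y^a/|y|$ have the same image under $g$. If $\lambda_i=0$, then all the $z^a_i$ vanish. If $\lambda_i>0$, then the $r$ points use different vertices of the $i$-th class, so every $z^a_i$ except the largest is at most $\theta$. This contradicts the choice of $\theta$.
\end{proof}

\end{document}
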